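\documentclass[10pt]{amsart}

\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,\, #2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\wid}{wid}
\DeclareMathOperator{\Out}{out}
\DeclareMathOperator{\In}{in}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title{Undecidability of tiling with 1 convex polytope}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 52C22, 68Q17}
\keywords{tiling, convex polytope, aperiodic monotile, undecidability}

\begin{abstract}
We show that no algorithm decides whether a given rational convex polytope tiles Euclidean space by congruent copies, the dimension being part of the input.
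We also construct, for every $d \geq 39692$, a convex polytope that tiles $\R^d$ but has no periodic tiling.
Both results hold whether or not reflections are allowed.
The polytopes are small perturbations of the Voronoi cell of the root lattice $A_d$, and their dihedral angles encode a given set of Wang tiles.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Convex tiles and undecidability}

Berger proved in 1966 that no algorithm decides whether a finite set of Wang tiles can tile the plane \cite{Be}.
Much later work has gone into obtaining the same behavior from few tiles.
Greenfeld and Tao found a translational tile in high dimension with no periodic tiling \cite{GT2}, and proved that tiling by translates of one tile is undecidable when the dimension is part of the input \cite{GT3}.
Kim proved undecidability for two connected polycubes in $\Z^3$ \cite{Ki}.
After OpenAI's aperiodic translational tile in $\Z^3$ \cite{OA}, Demaine and Langerman proved undecidability for a single polycube, with or without rotations and reflections \cite{DL}.
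Aperiodic monotiles under isometries are also known in the plane \cite{SM} and in space \cite{Ts}.

None of these tiles is convex, and convexity is a real obstacle.
By the theorem of Venkov and McMullen, a convex body that tiles by translations also tiles by a lattice \cite{Ve, Mc}.
By Rao's computer-assisted classification, a convex polygon that tiles the plane by congruent copies also tiles it periodically \cite{Ra}.
The recent undecidability result \cite{CP} concerns sets of convex prototiles.
For one convex tile, the closest result that we know is the Schmitt--Conway--Danzer biprism in $\R^3$, which is aperiodic provided that mirror images are banned \cite{Da}.
To our knowledge, it has been open whether tiling by one convex polytope is decidable, and whether one convex polytope can be aperiodic when all isometries are allowed.

We answer both questions.
Tiling by one rational convex polytope is undecidable, with the dimension as part of the input (Theorem \ref{thm:undec}).
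An aperiodic convex polytope exists in every dimension $d \geq 39692$ (Theorem \ref{thm:aper}).

Our starting point is the idea behind Kim's cyclic triomino problem \cite{Ki}.
Kim stores a state as the displacement of a column of identical tiles.
Such tiles can enforce only rules that are invariant under shifting all states, so Kim first shows that a shift-invariant problem is still undecidable.
We displace the fibers of a high-dimensional lattice instead of columns, and we take the Voronoi cells of the resulting set.
These cells are convex, but they must all be congruent.
We therefore need an undecidable problem in which all neighborhoods look \emph{the same}, up to a permutation of the coordinates.

Two further ideas have precedents.
Permutations were used to encode tiling rules in \cite{GT1}.
Displacing lattice layers so that all small neighborhoods stay congruent is the principle of the Engel sets in \cite{Ba}.

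Section 2 introduces the stacked domino problem and reduces Wang's problem to it.\\
Section 3 shows that every tiling by a perturbed Voronoi cell of $A_d$ satisfies a system of integer equations.\\
Section 4 chooses a perturbation for which these equations express a given stacked domino problem.\\
Section 5 derives the main results.

\subsection{Notation}

We write $e_1, e_2, \dots$ for the standard basis vectors.
The letters $a$ and $b$ always denote elements of $\{1,2,3\}$.

A \textbf{tiling} by a convex polytope $P$ is a family of congruent copies of $P$ that cover the space and have disjoint interiors.
All isometries are allowed, and the tiling need not be face-to-face.
A tiling is \textbf{periodic} if it is invariant under a full-rank lattice of translations.
By Bieberbach's theorem, this is the same as having a cocompact symmetry group.
The polytope is \textbf{aperiodic} if it has a tiling but no periodic tiling.
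A function on a lattice is \textbf{periodic} if it is invariant under a subgroup of finite index.

Two lists are \textbf{rearrangements} of each other if they have the same entries with the same multiplicities.

\section{Stacked domino problems and undecidability}

This section is purely combinatorial.
We define the stacked domino problem, encode Wang tiles in it, and then restate it in a form suited to Voronoi cells.

\subsection{The stacked domino problem}

A \textbf{cube} is a function $c$ that assigns a color to each of the six faces $\pm e_1, \pm e_2, \pm e_3$.
A \textbf{deck} is a non-empty list of cubes $c_1, \dots, c_k$, repetitions allowed, such that the lists $(c_\ell(e_a))_\ell$ and $(c_\ell(-e_a))_\ell$ are rearrangements of each other for each $a$.

A \textbf{solution} of a deck assigns a permutation $\sigma_x$ of $\{1, \dots, k\}$ to each $x \in \Z^3$, so that
\[
c_{\sigma_x(\ell)}(e_a) = c_{\sigma_{x+e_a}(\ell)}(-e_a) \qquad \text{for all } x,\ \ell,\ a.
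\]
Thus a solution consists of $k$ color-matching tilings of $\Z^3$, called \textbf{layers}, which together use every cube of the deck exactly once at every point.
The \textbf{stacked domino problem} asks whether a given deck has a solution.
Renumbering the layers here plays the role of adding a constant in Kim's problem.

Let $W$ be a non-empty set of Wang tiles with colors in a set $C$.
We assume $|C| \geq 2$, adding an unused color if necessary, and we put $q = |W| + |C|$.

\begin{theorem}\label{thm:deck}
From $W$ one can compute a deck of $98q$ cubes, two of which are equal, that has a solution if and only if $W$ tiles the plane.
It has a periodic solution if and only if $W$ has a periodic tiling.
\end{theorem}

\subsection{The selections and the deck}

We first express the matching rules of $W$ by counting conditions.
For $w \in W$ and $e \in \{\pm e_1, \pm e_2\}$, let $w(e)$ be the color of the side of $w$ facing $e$.
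Let $L$ be the disjoint union of $W$ and $C$.

Each $x \in \Z^2$ receives a partition $\cP_x$ of $L$, and each part receives a \textbf{quota}.
If $x \equiv 2e \pmod 7$ for some $e \in \{\pm e_1, \pm e_2\}$, the parts are
\[
\{\gamma\} \cup \{w \in W \mid w(e) = \gamma\} \qquad (\gamma \in C),
\]
each with quota $1$.
Every other point is called \textbf{plain}.
Its parts are $W$ and $C$, with quotas $1$ and $|C|-1$.

Each edge $xx'$ of $\Z^2$ receives a set $M_{xx'} \subset L$.
For $y \in \Z^2$ and $e \in \{\pm e_1, \pm e_2\}$, the four edges of the path $7y,\, 7y+e,\, \dots,\, 7y+4e$ receive, in order,
\[
W, \quad L, \quad L, \quad C.
\]
The last edge also ends the path that leaves $7(y+e)$ in direction $-e$, and it receives $C$ both times.
All remaining edges receive $\varnothing$.
Note that $M_{xx'}$ is a union of parts of $\cP_x$, and also of $\cP_{x'}$.

A \textbf{selection} is a family of sets $U_x \subset L$ $(x \in \Z^2)$ such that $U_x$ meets each part of $\cP_x$ in exactly its quota, and $U_x \cap M_{xx'} = U_{x'} \cap M_{xx'}$ on every edge.

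\begin{lemma}\label{lem:sel}
A selection exists if and only if $W$ tiles the plane.
A periodic selection exists if and only if $W$ has a periodic tiling.
\end{lemma}

\begin{proof}
At a plain point, the sets meeting the quotas are $U(w,\gamma) = \{w\} \cup (C \setminus \{\gamma\})$.
Such a set meets the quotas at a point congruent to $2e$ exactly when $\gamma = w(e)$.

Given a selection, let $w_y$ be the tile selected at $7y$.
The points $7y+e$, $7y+2e$ and $7y+3e$ carry the same set, and it contains $w_y$.
So this set is $U(w_y, w_y(e))$.
The edge from $7y+3e$ to $7y+4e$ then gives $w_y(e) = w_{y+e}(-e)$.

Conversely, let $(w_y)$ be a tiling and fix $w^* \in W$ and $\gamma^* \in C$.
Put $U(w_y, \gamma^*)$ at $7y$, put $U(w_y, w_y(e))$ at the three points above, and put $U(w^*,\gamma^*)$ everywhere else.
This is a selection.
Both constructions preserve periodicity.
\end{proof}

We now build the deck.
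Even floors of $\Z^3$ will identify the layers with $L$, and odd floors will hold a selection.
Let $\Gamma = (\Z/7\Z)^2 \times \Z/2\Z$, and call the elements of $\Gamma$ \textbf{types}.
Fix sets $V_x \subset L$ that meet the quotas at $x$ and depend only on $x \bmod 7$.

There is one cube $c_{t,\ell}$ for each type $t$ and each $\ell \in L$.
Its colors are pairs.
The first entry is $t$ on the face $e_a$, and $t - e_a$ on the face $-e_a$.
The second entry is given in Table \ref{tab:deck}, where $\cP_x(\ell)$ is the part containing $\ell$.

\begin{table}[ht]
\centering
\begin{tabular}{|c|c|c|c|}
\hline
type $t$ & face $e \in \{\pm e_1, \pm e_2\}$ & face $e_3$ & face $-e_3$ \\
\hline
$(x,0)$ & $\ell$ & $\cP_x(\ell)$ & $0$ \\
\hline
$(x,1)$ & $1$ if $\ell \in V_x \cap M_{x,x+e}$, otherwise $0$ & $0$ & $\cP_x(\ell)$ \\
\hline
\end{tabular}
\caption{Second entries of the colors of $c_{t,\ell}$}
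\label{tab:deck}
\end{table}

We have $|V_x \cap M_{xx'}| = |V_{x'} \cap M_{xx'}|$, since this number is $0$, $1$, $|C|-1$ or $|C|$ according as $M_{xx'}$ is $\varnothing$, $W$, $C$ or $L$.
Hence the faces $e_a$ of type $t$ and the faces $-e_a$ of type $t+e_a$ carry the same colors with the same multiplicities.
So the $98q$ cubes form a deck.
The cubes of type $(1,1,1)$ with $\ell \in C$ are all equal.

\begin{lemma}\label{lem:deck}
This deck has a solution if and only if a selection exists.
The same holds for periodic solutions and periodic selections.
\end{lemma}

\begin{proof}
Take a solution.
In each layer, moving by $e_a$ adds $e_a$ to the type.
Consider the $q$ layers that have type $0$ at the origin.
At each point of $\Z^3$, they use exactly the $q$ cubes whose type is the residue of that point.
On the floor $x_3 = 0$, each of them keeps a constant index $\ell$, and we name the layer by this index.

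At $(x,1)$, let layer $\ell$ use the cube with index $\beta_x(\ell)$.
The vertical faces show that the permutation $\beta_x$ of $L$ preserves each part of $\cP_x$.
So $U_x = \beta_x^{-1}(V_x)$ meets the quotas.
Since $M_{x,x+e}$ is a union of parts, layer $\ell$ shows a $1$ on the face $e$ exactly when $\ell \in U_x \cap M_{x,x+e}$.
Thus $(U_x)$ is a selection.

Conversely, take a selection.
Choose permutations $\beta_x$ that preserve each part of $\cP_x$ and send $U_x$ to $V_x$, depending only on $U_x$ and $x \bmod 7$.
Let layer $\ell$ use $c_{(x,0),\ell}$ at $(x,x_3)$ for even $x_3$, and $c_{(x,1),\beta_x(\ell)}$ for odd $x_3$.
These $q$ layers have matching colors, and at each point they use all cubes of one type.
Their translates by $98$ representatives of $\Gamma$ form a solution.
Both constructions preserve periodicity.
\end{proof}

Theorem \ref{thm:deck} follows from Lemmas \ref{lem:sel} and \ref{lem:deck}.

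\subsection{The patterns}

A Voronoi cell also depends on diagonal neighbors, about which a cube knows nothing.
We deal with this by enlarging each cube to a $3 \times 3 \times 3$ block and writing its colors only at the face centers.

Fix any deck $c_1, \dots, c_k$.
Let $N = \{-1,0,1\}^3$, $J = N \times \{1, \dots, k\}$ and $m = |J| = 27k$.
A \textbf{label} is a pair consisting of a \textbf{position} in $(\Z/3\Z)^3$ and either a color or a blank $*$.
For $j = (\omega, \ell) \in J$, the \textbf{pattern} $p_j$ assigns to $v \in N$ the label
\[
p_j(v) =
\begin{cases}
(\omega + v \bmod 3,\ c_\ell(e)) & \text{if } \omega + v \in \{e, 2e\} \text{ with } e \in \{\pm e_1, \pm e_2, \pm e_3\},\\
(\omega + v \bmod 3,\ *) & \text{otherwise.}
\end{cases}
\]
We call $\omega$ the position of $p_j$.
The label $p_j(v)$ depends only on $\omega + v$ and $\ell$.

\begin{lemma}\label{lem:bal}
For each $a$, the lists $\big((p_j(0), p_j(e_a))\big)_{j \in J}$ and $\big((p_j(-e_a), p_j(0))\big)_{j \in J}$ are rearrangements of each other.
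\end{lemma}

\begin{proof}
If $\omega_a \neq 1$, the entry $(\omega, \ell)$ of the first list equals the entry $(\omega + e_a, \ell)$ of the second.
If $\omega_a = 1$, compare it with the entry $(\omega - 2e_a, \ell)$ of the second list.
The positions agree.
All four labels are blank unless $\omega = e_a$.
In that case the colors are $c_\ell(e_a)$ in the first list and $c_\ell(-e_a)$ in the second, and the definition of a deck applies.
\end{proof}

For permutations $\tau_x$ of $J$ $(x \in \Z^3)$ and for $v \in N$, consider the condition
\begin{equation}\label{eq:pat}
p_{\tau_x(j)}(v) = p_{\tau_{x+v}(j)}(0) \qquad \text{for all } x \in \Z^3,\ j \in J.
\end{equation}

\begin{lemma}\label{lem:pat}
If the deck has a solution, then some $\tau$ satisfies \eqref{eq:pat} for all $v \in N$.
If some $\tau$ satisfies \eqref{eq:pat} for $v = \pm e_1, \pm e_2, \pm e_3$, then the deck has a solution.
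Both implications preserve periodicity.
\end{lemma}

\begin{proof}
Let $\sigma$ be a solution.
For $j = (r, \ell)$, write $x + r = 3y + \omega$ with $\omega \in N$, and put $\tau_x(j) = (\omega, \sigma_y(\ell))$.
Each $\tau_x$ is a permutation.
If $\omega + v \in N$, then \eqref{eq:pat} is immediate.
Otherwise its two sides have the same position, and both are blank unless $\omega + v = 2e$ for a unit vector $e$.
In that case their colors are $c_{\sigma_y(\ell)}(e)$ and $c_{\sigma_{y+e}(\ell)}(-e)$, which are equal.

Now let $\tau$ satisfy \eqref{eq:pat} for the six unit vectors.
Moving $x$ by $e_a$ adds $e_a$ to the position of $p_{\tau_x(j)}$ modulo $3$.
So the same $k$ indices $j$ have position $0$ at every point $3y$.
For these, write $\tau_{3y}(j) = (0, \sigma_y(j))$.
By \eqref{eq:pat}, the pattern $p_{\tau_{3y+e_a}(j)}$ has color $c_{\sigma_y(j)}(e_a)$ at $0$, and color $c_{\sigma_{y+e_a}(j)}(-e_a)$ at $e_a$.
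A pattern with position $e_a$ has the same color at $0$ and at $e_a$.
Hence $\sigma$ is a solution, after renumbering the $k$ indices.
Periodicity is preserved by both formulas.
\end{proof}

\section{Tilings by perturbed Voronoi cells}

In this section we study all tilings by a polytope close to the Voronoi cell of $A_d$.
The cell itself has only one tiling.
For a small perturbation, we show that the tiles can still be addressed by lattice points, and that their orientations satisfy an exact equation around every ridge.

\subsection{The unperturbed cell}

Let $n = d+1 \geq 5$.
We work in the $d$-dimensional space $H = \{y \in \R^n \mid \sum y_i = 0\}$, with orthogonal projection $\Pi \colon \R^n \to H$.
Let $\Lambda = H \cap \Z^n$.
The \textbf{roots} are the vectors $e_i - e_j$ with $i \neq j$.
Two roots are \textbf{adjacent} if their inner product is $1$.
We write $\tr_z$ for the translation by $z$.

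Put $\wid(y) = \max y_i - \min y_i$.
Subtracting $(\max y_i + \min y_i)/2$ from all coordinates of $y$ gives
\begin{equation}\label{eq:wid}
2\ip{y}{z} \leq \wid(y) \sum_i |z_i| \leq \wid(y)\, |z|^2 \qquad (y \in H,\ z \in \Lambda).
\end{equation}
Hence the Voronoi cell of $\Lambda$ is
\[
Q = \{y \in H \mid \wid(y) \leq 1\} = \{y \in H \mid \ip{y}{v} \leq 1 \text{ for all roots } v\}.
\]
A proper face of $Q$ is specified by which coordinates are largest and which are smallest.
So the facets correspond to roots, the ridges (faces of dimension $d-2$) correspond to pairs of adjacent roots, and every dihedral angle is $2\pi/3$.
The symmetry group $G$ of $Q$ consists of the coordinate permutations and their negatives \cite[Chapter 4]{CS}.

The \textbf{density} of a polytope at a point is the fraction of a sufficiently small ball around the point that it occupies.
In a tiling, the densities at any point add up to $1$.

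\begin{lemma}\label{lem:unique}
The only tiling of $H$ by congruent copies of $Q$ that contains $Q$ is $\{Q + z \mid z \in \Lambda\}$.
\end{lemma}

\begin{proof}
Let $F$ be the facet of $Q$ with normal $v$.
Some other tile $T$ has a facet $F'$ that meets $F$ in dimension $d-1$.
Suppose $F \not\subset F'$.
Then a ridge of $T$ meets the relative interior of $F$ in dimension $d-2$.
Choose a point of this intersection that lies on no face of dimension at most $d-3$ of any tile.
Every tile has density $0$, $1/3$, $1/2$ or $1$ there.
The tiles $Q$ and $T$ contribute $1/2$ and $1/3$, and the remaining $1/6$ cannot be supplied.
So $F \subset F'$, and by symmetry $F = F'$.

The mirror image of $Q$ in $F$ is $Q + v$.
Both $T$ and $Q+v$ have the facet $F$, lie on the same side of it, and have dihedral angles $2\pi/3$.
So the outer normals of $T$, scaled to length $\sqrt2$, include $-v$ and all roots adjacent to $-v$.
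These vectors generate all roots by reflections.
The normals of $T$ form a congruent copy of the root system and are closed under their own reflections, so they are exactly the roots.
Thus $T$ is a translate of $Q$, and $T = Q + v$.
Repeating the argument shows that every $Q + z$ is a tile.
\end{proof}

\subsection{The triangle equation}

Let $\cZ$ be the set of non-zero vectors of $\Lambda$ with all coordinates in $\{-1,0,1\}$.
Given a map $u \colon \cZ \to \Pi(\Z^n)$, define
\[
P_\eps = \big\{ y \in H \ \big|\ 2\ip{y}{z + \eps u(z)} \leq |z + \eps u(z)|^2 \text{ for all } z \in \cZ \big\}.
\]
By \eqref{eq:wid}, $P_0 = Q$.
For any $\delta \in (0,1)$ we have $(1-\delta) Q \subset P_\eps \subset (1+\delta) Q$ when $\eps$ is small.
For $h \in G$, the polytope $hP_\eps$ is given by the same formula with $u$ replaced by
\[
u_h(z) = h\, u(h^{-1} z).
\]

For adjacent roots $v$ and $v'$, define the integer
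\begin{equation}\label{eq:alpha}
\alpha_h(v,v') = \ip{2v' - v}{u_h(v)} + \ip{2v - v'}{u_h(v')}.
\end{equation}
Since $|v|^2 = |v'|^2 = 2$ and $\ip{v}{v'} = 1$, the cosine of the angle between $v + \eps u_h(v)$ and $v' + \eps u_h(v')$ is $\frac12 + \frac{\eps}{4}\alpha_h(v,v') + O(\eps^2)$.
So the corresponding dihedral angle of $hP_\eps$ is
\begin{equation}\label{eq:angle}
\frac{2\pi}{3} + \frac{\eps}{2\sqrt3}\, \alpha_h(v,v') + O(\eps^2).
\end{equation}

The \textbf{triangle equation} for a map $z \mapsto h_z$ from $\Lambda$ to $G$ is
\begin{equation}\label{eq:tri}
\alpha_{h_z}(v, v') + \alpha_{h_{z+v}}(-v,\, v'-v) + \alpha_{h_{z+v'}}(-v',\, v-v') = 0.
\end{equation}

\begin{theorem}\label{thm:rigid}
Given $u$ and a rational $\eps_0 > 0$, one can compute a rational $\eps \in (0, \eps_0]$ such that $P_\eps$ is a $d$-dimensional polytope with the following property.
If $P_\eps$ tiles $H$, there is a map $z \mapsto h_z$ from $\Lambda$ to $G$, with $h_0$ the identity, that satisfies \eqref{eq:tri} for all $z$ and all adjacent roots $v$, $v'$.
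If $P_\eps$ has a periodic tiling, this map can be chosen periodic.
\end{theorem}

We prove a local version first.
The distance between two isometries $y \mapsto Ay + y_0$ and $y \mapsto A'y + y_0'$ is defined as $|y_0 - y_0'| + \|A - A'\|$, with the operator norm.
It does not change when both are composed on the left with the same isometry.

A \textbf{patch} is a family of isometries $g_i$ of $H$ such that the tiles $g_i(P_\eps)$ have disjoint interiors.
Its \textbf{frames} are the isometries $f = g_i h^{-1}$ with $h \in G$.
We call $h$ the \textbf{orientation} of $f$; the tile belonging to $f$ is $f(hP_\eps)$.

Suppose that $P_\eps$ contains the ball of radius $1/2$ around $0$.
Then \emph{any two frames are at distance at least $1$}.
Indeed, frames of different tiles send $0$ to points at least $1$ apart.
Different elements of $G$ send some root to different roots, so they differ by at least $1$ in operator norm.

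Call an integer $R \geq 2$ \textbf{good} if, for $\eps = 1/R$, the set $P_\eps$ contains this ball and lies in $2Q$, and the following holds.
Whenever a patch covers the ball of radius $R$ around $0$ and has the identity as a frame $f_0$,
\begin{enumerate}
\item[(i)] for each root $v$ there is a frame $f_v$ within distance $1/10$ of $\tr_v$;
\item[(ii)] the orientations $h_0$, $h_v$, $h_{v'}$ of $f_0$, $f_v$, $f_{v'}$ satisfy \eqref{eq:tri} at $z = 0$, for all adjacent roots $v$, $v'$.
\end{enumerate}

\begin{lemma}\label{lem:good}
Every sufficiently large $R$ is good, and it is decidable whether a given $R$ is good.
\end{lemma}

\begin{proof}
Only the tiles that meet the ball of radius $R$ matter, and a volume comparison bounds their number.
There are finitely many possible orientations.
So being good is a first-order statement about real numbers with rational coefficients, and it is decidable by Tarski's theorem \cite{Ta}.

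Suppose that infinitely many $R$ are not good, and take a patch violating (i) or (ii) for each large one.
The points $g_i(0)$ of a patch are at least $1$ apart.
By a diagonal argument, we may assume that the patches converge on every bounded region.
The limit is a tiling by copies of $Q$ that contains $Q$, so it is the tiling of Lemma \ref{lem:unique}.
Hence, for each $z \in \Lambda$, there are frames $f_z$ converging to $\tr_z$ whose orientation $h_z$ is eventually constant.
Their tiles are eventually the only ones that meet any given bounded region.
In particular, (i) holds for large $R$.

Fix adjacent roots $v$, $v'$ and put $y_0 = (v+v')/3$.
We have $2\ip{y_0}{z} < |z|^2$ for every $z \in \Lambda \setminus \{0, v, v'\}$.
For $z \in \cZ$, the left side is at most $4/3$ at the other roots and at most $8/3$ at non-roots, where $|z|^2 \geq 4$.
For $z \notin \cZ$, the strict inequality follows from \eqref{eq:wid}.
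The same holds as seen from $v$ and from $v'$.

So there is a ball $B$ around $y_0$ that, for large $R$, meets only the tiles of $f_0$, $f_v$ and $f_{v'}$.
Inside $B$, each of them is a wedge cut out by two of its defining inequalities.
The three pairs of inequalities are those of the three pairs of roots in \eqref{eq:tri}.

For large $R$, the edge of the first wedge passes through the interior of $B$.
At a point of this edge, the first wedge has density close to $1/3$.
Each of the other two has density $0$, $1/2$, $1$, or its dihedral angle divided by $2\pi$, which is also close to $1/3$.
The densities add up to $1$, so the last case holds for both.
Thus the three dihedral angles add up to exactly $2\pi$.
By \eqref{eq:angle}, the left side of \eqref{eq:tri} is $O(\eps)$.
It is an integer, so it vanishes for large $R$.
This gives (ii), a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
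Search for a good $R \geq 1/\eps_0$ and put $\eps = 1/R$.
Given a tiling, choose for each tile $T$ an isometry $g_T$ with $g_T(P_\eps) = T$.
For a frame $f$, apply (i) to the patch $(f^{-1} g_T)_T$.
For each root $v$, we obtain a unique frame $f \cdot v$ within distance $1/10$ of $f \circ \tr_v$.

The frame $(f \cdot v) \cdot v'$ is within distance $(2 + \sqrt2)/10 < 1/2$ of $f \circ \tr_{v+v'}$.
Different frames are at distance at least $1$, so
\[
(f \cdot v) \cdot v' = (f \cdot v') \cdot v, \qquad (f \cdot v) \cdot (-v) = f,
\]
and $(f \cdot v) \cdot v' = f \cdot (v+v')$ whenever $v + v'$ is a root.
The basis $e_i - e_{i+1}$ of $\Lambda$ therefore defines an action of $\Lambda$ on the frames, and every root $v$ acts as $f \mapsto f \cdot v$.
Fix a frame $f$ whose orientation is the identity, and let $h_z$ be the orientation of $f \cdot z$.
Then (ii), applied at the frame $f \cdot z$, is \eqref{eq:tri}.

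Suppose the tiling is invariant under a full-rank lattice $\Lambda'$.
Choose the $g_T$ so that $g_{T+y} = \tr_y \circ\, g_T$ for $y \in \Lambda'$.
Then $\Lambda'$ acts on the frames with finitely many orbits, preserves orientations, and commutes with the action of $\Lambda$.
A subgroup of finite index in $\Lambda$ fixes each of these orbits.
Hence $z \mapsto h_z$ is periodic.
\end{proof}

\subsection{Voronoi cells of a displaced lattice}

The next lemma will be used to construct tilings.

\begin{lemma}\label{lem:vor}
Let $\kappa = 1/(100n^2)$, and let $X \colon \Lambda \to H$ satisfy
\[
|X(z+z') - X(z) - z'| \leq \kappa |z'| \qquad (z, z' \in \Lambda).
\]
Then the Voronoi cell of $X(z)$ in $X(\Lambda)$ is cut out by the points $X(z+z')$ with $z' \in \cZ$.
\end{lemma}

\begin{proof}
We may assume $z = 0$ and $X(0) = 0$.
Let $y$ satisfy $2\ip{y}{X(z')} \leq |X(z')|^2$ for all $z' \in \cZ$.
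Note that $|y| \leq \sqrt n \wid(y)$.
A root $v$ with $\ip{y}{v} = \wid(y)$ gives $(1 - \kappa\sqrt{2n}) \wid(y) \leq (1+\kappa)^2$.
Hence $\wid(y) \leq 1 + 3\kappa\sqrt n \leq 2$.

Let $z' \in \Lambda \setminus (\cZ \cup \{0\})$.
Its largest coordinate in absolute value is at least $2$, so $|z'|^2 - \sum |z'_i| \geq |z'|^2/(2n)$.
By \eqref{eq:wid},
\[
2\ip{y}{X(z')} \leq \wid(y) \sum |z_i'| + 2\kappa |y| |z'| \leq \sum |z'_i| + 7\kappa\sqrt n\, |z'|^2 .
\]
Since $|X(z')|^2 \geq (1-2\kappa)|z'|^2$ and $2\kappa + 7\kappa\sqrt n < 1/(2n)$, we get $2\ip{y}{X(z')} < |X(z')|^2$.
\end{proof}

\section{Encoding the stacked domino problem with a convex polytope}

We now combine the patterns of Section 2 with the triangle equation of Section 3.

\begin{theorem}\label{thm:main}
Given a deck of $k$ cubes and an integer $d \geq 27k + 2$, one can compute a convex polytope $P \subset \R^d$, with vertex coordinates in $\mathbb{Q}(\sqrt{d+1})$, such that:
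\begin{enumerate}
\item $P$ tiles $\R^d$ if and only if the deck has a solution;
\item $P$ has a periodic tiling if and only if the deck has a periodic solution.
\end{enumerate}
In both cases the tiling can be chosen face-to-face.
If two cubes of the deck are equal, then $P$ has a mirror symmetry.
\end{theorem}

\subsection{The polytope}

Let $n = d+1$ and $\rho = n - m \geq 3$, where $m = |J| = 27k$.
The first $\rho$ coordinates of $\R^n$ are called \textbf{marked}, and the other $m$ are indexed by $J$.
For $z \in \Lambda$, put $\bar z = (z_1, z_2, z_3)$.

Choose numbers $s_1, \dots, s_\rho$, and a number $\theta(\lambda)$ for each label $\lambda$, that are pairwise distinct positive integer powers of $100$.
We call these numbers the \textbf{symbols}.
Let $s = (s_1, \dots, s_\rho, 0, \dots, 0) \in \Z^n$, and let $S$ be the diagonal matrix with diagonal $s$.
For $v \in N$, let $\Delta(v) \in \Z^n$ be zero on the marked coordinates, with
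\[
\Delta(v)_j = \theta(p_j(v)) - \theta(p_j(0)) \qquad (j \in J).
\]
Define
\[
u(z) = \Pi\big(Sz + \Delta(\bar z)\big) \qquad (z \in \cZ).
\]
The term $Sz$ makes the marked axes recognizable, and the term $\Delta(\bar z)$ carries the patterns.

Let $K = \max s_i + m \max \theta$.
Take $\eps$ from Theorem \ref{thm:rigid} with $\eps_0 = 1/(100n^2K)$, and put $P = P_\eps$.

The polytope $P \subset H$ has rational vertices.
The reflection of $\R^n$ that exchanges $(1, \dots, 1)/\sqrt n$ and $e_n$ has entries in $\mathbb{Q}(\sqrt n)$ and carries $H$ onto $\R^d$.
This gives the coordinates required in Theorem \ref{thm:main}, and we continue to work in $H$.
If two cubes are equal, then two patterns are equal.
The transposition $h$ of their coordinates satisfies $u_h = u$, so it is a mirror symmetry of $P$.

\begin{lemma}\label{lem:exist}
If the deck has a solution, then $P$ has a face-to-face tiling.
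If the solution is periodic, the tiling can be chosen periodic.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:pat}, some $\tau$ satisfies \eqref{eq:pat} for all $v \in N$.
For $x \in \Z^3$, let $\xi(x) \in \Z^n$ be zero on the marked coordinates, with $\xi(x)_j = \theta(p_{\tau_x(j)}(0))$ for $j \in J$.
Put
\[
X(z) = z + \eps\, \Pi\big(Sz + \xi(\bar z)\big) \qquad (z \in \Lambda).
\]
By the choice of $\eps_0$, Lemma \ref{lem:vor} applies to $X$.

Fix $z$.
Let $h$ be the coordinate permutation that fixes the marked coordinates and satisfies $(hy)_j = y_{\tau_{\bar z}(j)}$ for $j \in J$.
By \eqref{eq:pat}, $\xi(\bar z + v) - \xi(\bar z) = h\Delta(v)$ for every $v \in N$.
As $h$ commutes with $S$ and $\Pi$, we get
\[
X(z+z') - X(z) = z' + \eps u_h(z') \qquad (z' \in \cZ).
\]
So the Voronoi cell of $X(z)$ is $X(z) + hP$.
These cells form a face-to-face tiling.

If $\tau$ is periodic, then $z \mapsto \xi(\bar z)$ is invariant under a subgroup of finite index in $\Lambda$.
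The image of this subgroup under the invertible map $I + \eps\Pi S$ is a lattice of periods of $X(\Lambda)$.
\end{proof}

\subsection{Reading a solution from a tiling}

Suppose that $P$ tiles $H$, and let $z \mapsto h_z$ be given by Theorem \ref{thm:rigid}.
Write $h_z = \eta_z \pi_z$, where $\eta_z = \pm 1$ and $\pi_z$ is a coordinate permutation.
We will show that $\pi_z$ fixes the marked coordinates, that neighboring patterns agree, and that the signs cause no trouble.

We use only the triangles $o + e_i$, $o + e_j$, $o + e_l$, where $o \in \Z^n$ has coordinate sum $-1$ and $i$, $j$, $l$ are distinct.
By \eqref{eq:alpha}, the vertex $o + e_i$ contributes
\begin{equation}\label{eq:corner}
\ip{2e_l - e_j - e_i}{u_h(e_j - e_i)} + \ip{2e_j - e_l - e_i}{u_h(e_l - e_i)}, \qquad h = h_{o+e_i},
\end{equation}
to the triangle equation.
The projection $\Pi$ can be ignored here, since the left vectors lie in $H$.

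Each triangle equation is thus an integer relation among the symbols, and the absolute values of its coefficients add up to at most $48$.
The symbols are distinct powers of $100$, so the coefficient of every symbol is zero.
\emph{We may therefore treat the symbols as free generators of an abelian group.}
In particular, the terms in the $s_i$ and the terms in the $\theta(\lambda)$ vanish separately.

\begin{lemma}\label{lem:matrix}
Let $E, E_1, \dots, E_r \in \R^r$, where each $E_i$ is a rearrangement of $E$.
If $E_i(j) + E_j(i) = E(i) + E(j)$ for all $i$ and $j$, then $E_i = E$ for all $i$.
\end{lemma}

\begin{proof}
The matrix $D_{ij} = E_i(j) - E(j)$ is skew-symmetric.
Its row sums are zero, hence so are its column sums.
Therefore
\[
0 = \sum_i \big(|E_i|^2 - |E|^2\big) = 2\sum_j E(j) \sum_i D_{ij} + \sum_{i,j} D_{ij}^2 = \sum_{i,j} D_{ij}^2. \qedhere
\]
\end{proof}

\begin{lemma}\label{lem:marked}
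Every $\pi_z$ fixes each marked coordinate.
\end{lemma}

\begin{proof}
Fix $o$, and put $E_i = \pi_{o+e_i} s$ and $E(i) = E_i(i)$ for $1 \leq i \leq n$.
The terms of \eqref{eq:corner} in $s_1, \dots, s_\rho$ are $2E(i) - E_i(j) - E_i(l)$.
With
\[
B_{ij} = E_i(j) + E_j(i) - E(i) - E(j),
\]
the triangle equation says $B_{ij} + B_{jl} + B_{il} = 0$.
For distinct $i, j, i', j'$, add the equations for $iji'$ and $ijj'$, and subtract those for $ii'j'$ and $ji'j'$.
This gives $B_{ij} = B_{i'j'}$.
Since $n \geq 5$, all $B_{ij}$ with $i \neq j$ are equal, and hence zero.
Also $B_{ii} = 0$.

Summing over all $i$ and $j$ gives $\sum_i E(i) = s_1 + \dots + s_\rho$ in the free abelian group.
Each $E(i)$ is $0$ or one of these generators, so $E$ is a rearrangement of $s$.
By Lemma \ref{lem:matrix}, $E_i = E$ for all $i$.

Any two points of $\Lambda$ that differ by a root have the form $o + e_i$ and $o + e_j$.
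So $\pi_z s$ does not depend on $z$, and it equals $\pi_0 s = s$.
The numbers $s_1, \dots, s_\rho$ are distinct and non-zero, which proves the lemma.
\end{proof}

From now on we use only the terms in $\theta$.
Define a permutation $\tau^z$ of $J$ by $(\pi_z y)_j = y_{\tau^z(j)}$, and put
\[
\varphi^z_j(v) = \eta_z\, \theta\big(p_{\tau^z(j)}(\eta_z v)\big) \qquad (j \in J,\ v \in N).
\]
Before projection, the $\theta$-part of $u_{h_z}(z')$ is zero on the marked coordinates, and its coordinate $j \in J$ is $\varphi^z_j(\overline{z'}) - \varphi^z_j(0)$.
Define two vectors indexed by $J$:
\[
\Out_a^z(j) = \varphi^z_j(e_a) - \varphi^z_j(0), \qquad \In_a^z(j) = \varphi^z_j(0) - \varphi^z_j(-e_a).
\]
Changing the sign $\eta_z$ exchanges these two vectors.
So by Lemma \ref{lem:bal}, both are rearrangements of $\big(\theta(p_j(e_a)) - \theta(p_j(0))\big)_{j \in J}$.
In particular, every entry has the form $\theta(\lambda') - \theta(\lambda)$, where the position of $\lambda'$ is the position of $\lambda$ plus $e_a$.
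We call $\{\lambda, \lambda'\}$ the \textbf{support} of the entry.
The support determines the entry, because $e_a \not\equiv -e_a \pmod 3$.

\begin{lemma}\label{lem:step}
For all $z \in \Lambda$, $j \in J$ and $a$, we have $\Out_a^z = \In_a^{z + e_a - e_j}$.
\end{lemma}

\begin{proof}
Fix $o$ and $a$.
Put $E = \In_a^{o+e_a}$, and $E_j = \Out_a^{o+e_j}$ for $j \in J$.
We must show that $E_j = E$ for all $j$.

Take distinct $j, l \in J$.
By \eqref{eq:corner}, the vertices $o+e_a$, $o+e_j$ and $o+e_l$ contribute
\[
-E(j) - E(l), \qquad 2E_j(l) - E_j(j), \qquad 2E_l(j) - E_l(l),
\]
respectively. Hence
\begin{equation}\label{eq:step}
E(j) + E_j(j) + E(l) + E_l(l) = 2E_j(l) + 2E_l(j).
\end{equation}
Reduce this equation modulo $2$ in the free abelian group.
It shows that the symmetric difference $Y$ of the supports of $E(j)$ and $E_j(j)$ does not depend on $j$.

Suppose $Y \neq \varnothing$.
Both supports have two elements, so $Y$ has at most four elements and meets the support of every $E(j)$.
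But $E$ has nine entries with pairwise disjoint supports, one for each line in direction $e_a$ in $(\Z/3\Z)^3$.
This is a contradiction.

So $Y = \varnothing$, and $E_j(j) = E(j)$ for all $j$.
Now \eqref{eq:step} becomes $E_j(l) + E_l(j) = E(j) + E(l)$, and this also holds for $j = l$.
Lemma \ref{lem:matrix} gives $E_j = E$.
\end{proof}

Fix $j_0 \in J$, and embed $\Z^3$ in $\Lambda$ by $\iota(x) = \sum_a x_a (e_a - e_{j_0})$.

\begin{lemma}\label{lem:sign}
For every $x \in \Z^3$, we have $\eta_{\iota(x)} = 1$.
\end{lemma}

\begin{proof}
Take $a \neq b$.
The points $\iota(x)$, $\iota(x+e_a)$ and $\iota(x+e_b)$ form a triangle $o + e_{j_0}$, $o + e_a$, $o + e_b$.
Let $\varphi$, $\varphi^a$ and $\varphi^b$ be the functions $\varphi^z_{j_0}$ at these three points.
By Lemma \ref{lem:step},
\[
A_a := \varphi(e_a) - \varphi(0) = \varphi^a(0) - \varphi^a(-e_a).
\]
Put $D_a = \varphi^a(e_b - e_a) - \varphi^a(-e_a)$, and define $A_b$ and $D_b$ by exchanging $a$ and $b$.
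By \eqref{eq:corner}, the three vertices contribute $-A_a - A_b$, $2D_a - A_a$ and $2D_b - A_b$.
Hence
\begin{equation}\label{eq:sign}
D_a + D_b = A_a + A_b.
\end{equation}

Replace each generator $\theta(\lambda)$ by a free generator $[\omega]$ that records only the position $\omega$ of $\lambda$.
Then $\varphi(v)$ becomes $\eta[\omega + \eta v]$, where $\eta = \eta_{\iota(x)}$ and $\omega$ is the position of the pattern.
Likewise $\varphi^a(v)$ becomes $\eta'[\omega' + \eta' v]$, where $\eta' = \eta_{\iota(x+e_a)}$.
Comparing the two expressions for $A_a$ determines $\omega'$:
\[
\begin{aligned}
\eta' = \eta &: \quad \omega' = \omega + \eta e_a, & D_a &= \eta\big([\omega + \eta e_b] - [\omega]\big),\\
\eta' = -\eta &: \quad \omega' = \omega, & D_a &= \eta\big([\omega + \eta e_a] - [\omega + \eta(e_a - e_b)]\big).
\end{aligned}
\]
The coefficient of $[\omega]$ in $D_a$ is $-\eta$ in the first case and $0$ in the second.
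The same holds for $D_b$.
The coefficient of $[\omega]$ on the right side of \eqref{eq:sign} is $-2\eta$, so the first case holds for both.
Thus $\eta_{\iota(x)}$ does not depend on $x$, and $\eta_0 = 1$.
\end{proof}

\begin{lemma}\label{lem:read}
If $P$ tiles $H$, then the deck has a solution.
If $P$ has a periodic tiling, then the deck has a periodic solution.
\end{lemma}

\begin{proof}
Put $\tau_x = \tau^{\iota(x)}$.
By Lemmas \ref{lem:step} and \ref{lem:sign}, for all $x$, $j$ and $a$,
\[
\theta\big(p_{\tau_x(j)}(e_a)\big) - \theta\big(p_{\tau_x(j)}(0)\big)
= \theta\big(p_{\tau_{x+e_a}(j)}(0)\big) - \theta\big(p_{\tau_{x+e_a}(j)}(-e_a)\big).
\]
Each side is a difference of two distinct generators, so the labels agree term by term.
This is \eqref{eq:pat} for $v = \pm e_a$, and Lemma \ref{lem:pat} gives a solution.
If the tiling is periodic, we may take $z \mapsto h_z$ periodic by Theorem \ref{thm:rigid}.
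Then $\tau$ is periodic, and so is the solution.
\end{proof}

Lemmas \ref{lem:exist} and \ref{lem:read} complete the proof of Theorem \ref{thm:main}.

\section{Application of Theorem \ref{thm:main} to Wang tiles}

We use three known facts about Wang tiles.
It is undecidable whether a finite set tiles the plane \cite{Be}.
It is undecidable whether a finite set has a periodic tiling \cite{GK}.
There is a set of $11$ tiles with $4$ colors that tiles the plane but has no periodic tiling \cite{JR}.

\begin{theorem}\label{thm:undec}
No algorithm decides, given $d$ and a convex polytope $P \subset \R^d$ with rational vertices, whether $P$ tiles $\R^d$.
No algorithm decides whether $P$ has a periodic tiling.
Both statements remain true if reflections are forbidden, or if tilings are required to be face-to-face.
\end{theorem}

\begin{proof}
Given a set $W$ of Wang tiles, compute the deck of Theorem \ref{thm:deck}.
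Apply Theorem \ref{thm:main} with some $d \geq 27 \cdot 98q + 2$ for which $d+1$ is a perfect square.
The resulting polytope $P$ has rational vertices.
It tiles $\R^d$ if and only if $W$ tiles the plane, and it has a periodic tiling if and only if $W$ has one.
In both cases the tiling can be chosen face-to-face.
Since the deck has two equal cubes, $P$ has a mirror symmetry.
So every congruent copy of $P$ is also obtained without reflections.
\end{proof}

\begin{theorem}\label{thm:aper}
For every $d \geq 39692$, there is an aperiodic convex polytope in $\R^d$.
It has a mirror symmetry, and it has a face-to-face tiling.
\end{theorem}

\begin{proof}
For the set of \cite{JR} we have $q = 15$.
Theorem \ref{thm:deck} gives a deck of $1470$ cubes, two of them equal, that has a solution but no periodic solution.
Apply Theorem \ref{thm:main}, noting that $27 \cdot 1470 + 2 = 39692$.
\end{proof}

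\section{Conclusion}

A single convex polytope can simulate any set of Wang tiles, in a dimension linear in the number of tiles and colors.
The simulation preserves both tileability and periodic tileability.
So the periodicity that convexity guarantees for translational tilings, and for tilings of the plane, fails for congruent copies in high dimensions.
No bumps or dents are needed: it is enough that the dihedral angles around each ridge add up to $2\pi$.

Our results have two limitations.
First, the dimension in Theorem \ref{thm:undec} is unbounded, and we do not prove undecidability in a fixed dimension.
Our encoding stores its states in the finite group $G$, so a new idea seems necessary for this.
Second, the tilings of Lemma \ref{lem:exist} have $d-3$ independent periods.
Thus Theorem \ref{thm:aper} excludes cocompact symmetry groups, as in \cite{GT2}, but it does not exclude every translational symmetry.

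We do not know whether a convex polytope can exclude all symmetries of infinite order.
We have also made no attempt to optimize the bound $39692$, and we leave open the least dimension of an aperiodic convex polytope when reflections are allowed.

\end{document}
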